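\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Spectra of Capacity One]{Schr\"odinger Operators\\Whose Spectrum Has Capacity One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of a discrete one-dimensional Schr\"odinger operator has logarithmic capacity at least one. We show that in the extremal case the spectrum, regarded merely as a set, controls both the potential and the spectral type. On the line, if the spectrum lies in a homogeneous set of capacity one, then the potential is almost periodic and the spectrum is purely absolutely continuous; if the set has finitely many gaps, the potential is periodic. In particular, every potential whose spectrum lies in that of a subcritical Diophantine almost Mathieu operator is quasi-periodic, with the same frequency. On the half-line, if all but finitely many points of the spectrum lie in a set of capacity one with $g$ gaps, then there is no singular continuous spectrum and there are at most $g$ embedded eigenvalues. This number is attained for every even $g$.
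\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the discrete Schr\"odinger operator
\begin{equation}
[H\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\end{equation}
in $\ell^2(\Z)$ and its half-line counterpart $H^+$, which acts in $\ell^2(\Z^+)$, $\Z^+=\{1,2,\ldots\}$, with $\psi(0)=0$. The potential is an arbitrary bounded real sequence; nothing is assumed about decay, recurrence, or ergodicity. We ask what can be deduced from knowing the spectrum only as a set.

For the free spectrum the answer is known. Killip and Simon \cite{ks} proved that $\sigma(H)\subseteq[-2,2]$ forces $V\equiv0$. Damanik and Killip \cite{dk} proved that $H^+$ is purely absolutely continuous on $[-2,2]$ whenever it has only finitely many points of spectrum elsewhere. We will see that the relevant feature of $[-2,2]$ is its logarithmic capacity. The spectrum of $H$ always has capacity at least one, and $[-2,2]$ attains this minimum. So does the spectrum of any periodic potential, or of any ergodic potential whose Lyapunov exponent vanishes on the spectrum. The latter class includes many Cantor sets.

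A compact set $\Sigma\subset\R$ is \emph{homogeneous} if there is a $c>0$ such that $|\Sigma\cap(x-\delta,x+\delta)|\ge c\delta$ for all $x\in\Sigma$ and $0<\delta<1$. Its \emph{gaps} are the bounded components of $\R\setminus\Sigma$. We write $\rho$ for its equilibrium measure and $\omega_j$ for the $\rho$-measure of the part of $\Sigma$ to the left of the $j$th gap. The operator $H$ is \emph{reflectionless} on $\Sigma$ if $\langle\delta_n,(H-x-i0)^{-1}\delta_n\rangle$ is purely imaginary for all $n$ and almost every $x\in\Sigma$. Our first result is the following.

\begin{theorem}\label{T:line}
Let $\Sigma$ be a homogeneous set of capacity one. If $\sigma(H)\subseteq\Sigma$, then $V$ is almost periodic and its frequencies lie in the group generated by $1$ and the $\omega_j$. Moreover, $\sigma(H)=\Sigma$, and $H$ is reflectionless on $\Sigma$ and purely absolutely continuous.
\end{theorem}

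Let $\Sigma_{\lambda,\alpha}$ denote the spectrum of the almost Mathieu operator, whose potential is $2\lambda\cos(2\pi n\alpha)$. For this set, Theorem~\ref{T:line} says that quasi-periodicity can be read from the spectrum.

\begin{theorem}\label{T:amo}
Let $0<\lambda<1$ and let $\alpha$ be Diophantine. If $V$ is any bounded potential for which $\sigma(H)\subseteq\Sigma_{\lambda,\alpha}$, then $V(n)=v(n\alpha)$ for some continuous $v:\R/\Z\to\R$, and $H$ is purely absolutely continuous.
\end{theorem}

By a \emph{finite gap set} we mean a finite union of non-degenerate compact intervals. For these sets more is true.

\begin{theorem}\label{T:per}
If $\sigma(H)$ is contained in a finite gap set of capacity one, then $V$ is periodic.
\end{theorem}

In particular, a potential that has the same spectrum as a periodic potential is itself periodic.

Earlier theorems with conclusions of this kind need more than the location of the spectrum. Sodin and Yuditskii \cite{sy} obtain almost periodicity for Jacobi matrices with homogeneous spectrum that are assumed to be reflectionless. That property is supplied by Kotani theory \cite{simon} when the operator is ergodic with zero Lyapunov exponent, and by Remling's theorem \cite{rem} for the right limits of an operator already known to have absolutely continuous spectrum. Damanik, Killip, and Simon \cite{dks1} extended the theorem of \cite{ks} to a periodic background $V_0$, under a hypothesis on the two operators with potentials $V_0\pm W$. VandenBoom \cite{vdb} showed that reflectionless discrete Schr\"odinger operators with at most two gaps are periodic. The proof of Theorem~\ref{T:per} removes the restriction on the number of gaps.

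On the half-line there is less rigidity: already for $[-2,2]$ there are non-zero potentials without bound states \cite{dhks}. Nevertheless, the spectrum still controls the spectral type.

\begin{theorem}\label{T:half}
Let $\Sigma$ be a finite gap set of capacity one with $g$ gaps. If $\sigma(H^+)\setminus\Sigma$ is finite, then $V$ is asymptotic to a periodic potential with spectrum $\Sigma$. Moreover, $H^+$ has no singular continuous spectrum and has at most $g$ eigenvalues in $\Sigma$.
\end{theorem}

The case $g=0$ is the discrete theorem of \cite{dk}. For $g>0$, embedded eigenvalues really can occur.

\begin{theorem}\label{T:sharp}
For every even $g$ there are $\Sigma$ and $H^+$ as in Theorem~\ref{T:half} such that $H^+$ has exactly $g$ eigenvalues in the interior of $\Sigma$.
\end{theorem}

That $H^+$ has \emph{some} absolutely continuous spectrum throughout $\Sigma$ follows from Szeg\H o theory on such sets \cite{chr,py}. That theory places no restriction on the singular part of the spectral measure, and for general Jacobi matrices there is none. For $\Sigma=[-2,2]$, the effect of infinitely many bound states is studied in \cite{dks1,dr}.

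Three questions are left open here. We do not know whether the bound $g$ is attained when $g$ is odd, what replaces Theorem~\ref{T:half} when there are infinitely many gaps, or which functions $v$ occur in Theorem~\ref{T:amo}.

The whole-line results rest on an inequality that holds for all potentials. For a compact set $K\subset\R$, the Chebyshev number $t_p(K)$ is the least value of $\sup_K|T|$ among real monic polynomials $T$ of degree $p$.

\begin{theorem}\label{T:cheb}
For every bounded potential and every $p\ge1$, the number $t_p=t_p(\sigma(H))$ is at least $2$, and
\[
\sup_{n\in\Z}|V(n+p)-V(n)|\le2\bigl[t_p^2\,(t_p^2-4)\bigr]^{1/4}.
\]
\end{theorem}

Since $t_p^{1/p}$ converges to the capacity, this includes the lower bound on the capacity mentioned above.

Theorem~\ref{T:cheb} is proved in Section~\ref{S:2}. The observation behind it is that the compression of $T(H)$ to a residue class modulo $p$ is again a discrete Schr\"odinger operator. The trial function method of \cite{dhks} then yields an approximate form of the ``magic formula'' of \cite{dks2}. Theorems~\ref{T:line} and~\ref{T:amo} follow from this and the asymptotics of Chebyshev numbers found in \cite{csyz}. Section~\ref{S:3} treats finite gap sets.

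For the half-line we follow \cite{dks2} in passing to a block Jacobi matrix, and \cite{dk} in describing the absence of bound states through Verblunsky coefficients. Section~\ref{S:4} gives an asymptotic identity for a weighted $\ell^2$ norm of these coefficients. In Section~\ref{S:5} we show that every embedded eigenvalue, and every closed gap, uses up a fixed share of this norm. Singular continuous spectrum is excluded in Section~\ref{S:6}, by adapting an argument of Kiselev \cite{kis}. The example required for Theorem~\ref{T:sharp} is built in Section~\ref{S:7}.

\section{Chebyshev Numbers and Almost Periods}\label{S:2}

Let $S$ denote the shift on $\ell^2(\Z)$. If $V$ has period $p$ and discriminant $\Delta$, then $\Delta(H)=S^p+S^{-p}$; see \cite{dks2}. We show that an approximate version of this identity follows from a bound on the norm alone.

\begin{prop}\label{P:magic}
Let $T$ be a real monic polynomial of degree $p\ge1$ and let $t=\|T(H)\|$. Then $t\ge2$ and, for every $n\in\Z$,
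\[
\bigl\|[T(H)-S^p-S^{-p}]\delta_n\bigr\|^2\le t\sqrt{t^2-4}.
\]
\end{prop}

\begin{proof}
Put $A=T(H)$ and $B=A-S^p-S^{-p}$. Expanding powers of $H$ as sums over paths shows that $B_{n,m}=0$ when $|n-m|\ge p$. By translation, it suffices to treat $n=0$.

Given $\tau>2$, choose $r\in(0,1)$ with $r+r^{-1}=\tau$ and define
\[
f_\pm=\sum_{k\in\Z}(\pm1)^kr^{|k|}\delta_{kp}.
\]
Then $\|f_\pm\|^2=\tau/\sqrt{\tau^2-4}$ and
\begin{equation}\label{E:fpm}
(\tau\mp A)f_\pm=\sqrt{\tau^2-4}\,\delta_0\mp Bf_\pm.
\end{equation}
As $B$ does not couple distinct multiples of $p$, we have $\langle f_+,Bf_+\rangle=\langle f_-,Bf_-\rangle$. Hence
\begin{equation}\label{E:forms}
\langle f_+,(\tau-A)f_+\rangle+\langle f_-,(\tau+A)f_-\rangle=2\sqrt{\tau^2-4}.
\end{equation}
The left-hand side is at least $2(\tau-t)\|f_\pm\|^2$. This gives $t\ge4/\tau$, and so $t\ge2$.

Now take $\tau>t$, so that both $\tau\pm A$ are positive. By \eqref{E:fpm},
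\[
h:=(\tau+A)f_--(\tau-A)f_+=B(f_++f_-)=2\sum_{k\text{ even}}r^{|k|}B\delta_{kp}.
\]
The terms of the last sum have disjoint supports, so $\|h\|\ge2\|B\delta_0\|$. On the other hand, the Cauchy--Schwarz inequality for the forms $\tau\pm A$, whose sum is $2\tau$, combines with \eqref{E:forms} to give
\[
\|h\|^2\le\bigl(2\tau\|h\|^2\bigr)^{1/2}\bigl(2\sqrt{\tau^2-4}\bigr)^{1/2}.
\]
Thus $\|B\delta_0\|^2\le\tau\sqrt{\tau^2-4}$. Let $\tau\downarrow t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cheb}]
Let $T(x)=x^p+cx^{p-1}+\cdots$ be the extremal polynomial for $\sigma(H)$, so that $\|T(H)\|=t_p$. A path of length $p$ from $n$ to $n+p-1$ pauses exactly once. Therefore
\[
B_{n,n+p-1}=c+V(n)+\cdots+V(n+p-1),
\]
and $V(n+p)-V(n)$ is the difference of two entries of $B$. By Proposition~\ref{P:magic}, each entry has modulus at most $[t_p^2(t_p^2-4)]^{1/4}$.
\end{proof}

\noindent\textit{Example.} For $V=\lambda(\delta_0-\delta_1)$, the operator $H$ has two eigenvalues $\pm t_1$, where $t_1^2-4=\lambda^4/(1+\lambda^2)$. Since $|V(1)-V(0)|=2|\lambda|$, the exponent $1/4$ cannot be improved.

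\medskip

To apply Theorem~\ref{T:cheb} we need to know when $t_p$ is near $2$. Regard $\omega=(\omega_j)$ as a point in a product of copies of $\R/\Z$, one for each gap, with the product topology.

\begin{prop}[Christiansen--Simon--Yuditskii--Zinchenko]\label{P:csyz}
Let $\Sigma$ be homogeneous and of capacity one. For each $\varepsilon>0$ there are a $p_0$ and an open neighbourhood $U$ of $0$ such that $t_p(\Sigma)<2+\varepsilon$ whenever $p\ge p_0$ and $p\omega\in U$.
\end{prop}

In \cite{csyz} this appears in the following form. Suppose $\Sigma$ is regular and obeys the Parreau--Widom condition and the Direct Cauchy Theorem, as homogeneous sets do. Then $t_p(\Sigma)/\|F_{\chi^p}\|_\infty\to2$. Here $F_\chi$ is the Widom minimizer for the character $\chi$, and the relevant character has coordinates $e^{-2\pi i\omega_j}$. The number $\|F_\chi\|_\infty$ depends continuously on the character and equals $1$ for the trivial one.

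\begin{proof}[Proof of Theorem~\ref{T:line}]
Fix $\varepsilon>0$. As $t_p(\sigma(H))\le t_p(\Sigma)$, Theorem~\ref{T:cheb} and Proposition~\ref{P:csyz} provide $p_0$ and $U$ such that $\|V(\cdot+p)-V\|_\infty\le\varepsilon$ whenever $p\ge p_0$ and $p\omega\in U$. Let $p$ be any integer with $p\omega\in U$. By compactness, there are arbitrarily large $q$ for which $q\omega$ is so near $0$ that $q\omega$ and $(p+q)\omega$ both lie in $U$. Hence
\begin{equation}\label{E:ap}
\|V(\cdot+p)-V\|_\infty\le2\varepsilon\quad\text{whenever }p\omega\in U.
\end{equation}
So $n\omega\mapsto V(n)$ is well defined and uniformly continuous, and it extends continuously to the compact group $\overline{\Z\omega}$. This proves almost periodicity and the statement about frequencies.

The hull of $V$ is now an ergodic family, all of whose members have the same spectrum. Let $dN$ be its density of states and $L\ge0$ its Lyapunov exponent. The logarithmic potential of $\rho$ vanishes on $\Sigma$, and $\Sigma$ contains the support of $dN$. By the Thouless formula,
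\[
\int L\,d\rho=\iint\log|x-y|\,d\rho(x)\,dN(y)=0.
\]
On $\Sigma$, the measure $\rho$ dominates the equilibrium measure of the convex hull of $\Sigma$. Therefore $L=0$ Lebesgue almost everywhere on $\Sigma$. By Kotani theory \cite{simon}, almost every member of the hull is reflectionless on $\Sigma$. This property is preserved under pointwise limits of uniformly bounded potentials \cite{rem}, so it holds for $H$.

A reflectionless operator has spectrum at almost every point of $\Sigma$, so $\sigma(H)=\Sigma$ by homogeneity. Lastly, an operator that is reflectionless on its homogeneous spectrum is purely absolutely continuous \cite{sy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:amo}]
The set $\Sigma_{\lambda,\alpha}$ is homogeneous \cite{lyzz}, and the Lyapunov exponent vanishes on it \cite{bj}. By the Thouless formula, the set has capacity one and its equilibrium measure is the density of states. The gap labelling theorem (see \cite{df}) then gives $\omega_j\in\Z+\Z\alpha$. So $p\omega\in U$ once $p\alpha$ is near enough to an integer, and the claims follow from \eqref{E:ap} and Theorem~\ref{T:line}.
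\end{proof}

\section{Sets With Finitely Many Gaps}\label{S:3}

Let $\Sigma$ be a finite gap set with $g\ge1$ gaps. Form the Riemann theta function
\[
\Theta(z)=\sum_{m\in\Z^g}e^{\pi i\,m\cdot\tau m+2\pi i\,m\cdot z}
\]
of the associated hyperelliptic curve, taking the $a$-cycles to lie over the gaps. We use the following description of the reflectionless Jacobi matrices with spectrum $\Sigma$; see \cite[Chapters~8 and~9]{teschl}. For each such matrix there are $z\in\C^g$, $u\in\R^g$, and $c\ne0$ such that $\Theta_n=\Theta(z+nu)$ never vanishes, the off-diagonal entries obey
\begin{equation}\label{E:theta}
a_n^2=c\,\Theta_{n+1}\Theta_{n-1}/\Theta_n^2,
\end{equation}
and the diagonal entries depend only on $nu$ modulo $\Z^g$. As in \cite{vdb}, the starting point is that $a_n\equiv1$ is a severe constraint on $\Theta$.

\begin{proof}[Proof of Theorem~\ref{T:per}]
If the set is an interval, then $t_1=2$ and $V$ is constant by Theorem~\ref{T:cheb}. Otherwise, Theorem~\ref{T:line} shows that \eqref{E:theta} holds with $a_n\equiv1$. Thus $\log|\Theta_n|$ is a polynomial in $n$ of degree at most two. Since $|\Theta_n|$ is almost periodic, it must be constant. Hence $|\Theta|$ is constant on $z+G$, where $G$ is the closure of $\Z u$ in $\R^g/\Z^g$. If $G$ is finite, then $V$ is periodic.

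Suppose $G$ is infinite. It then contains the image of a line $\R\xi$ with $\xi\in\R^g\setminus\{0\}$. The entire function $h(s)=\Theta(z+s\xi)$ has constant modulus on $\R$, so $h(s)\overline{h(\bar s)}$ is constant on $\C$. In particular,
\begin{equation}\label{E:const}
|\Theta(z+is\xi)|\,|\Theta(z-is\xi)|=|\Theta(z)|^2\quad\text{for all }s\in\R.
\end{equation}
The matrix $Y=\operatorname{Im}\tau$ is positive definite, and
\[
w\mapsto|\Theta(w)|\exp\{-\pi\operatorname{Im}w\cdot Y^{-1}\operatorname{Im}w\}
\]
is a continuous function on the compact group $\C^g/(\Z^g+\tau\Z^g)$. Choose $s_k\to\infty$ so that $is_k\xi\to0$ in this group. Along this sequence, the left-hand side of \eqref{E:const} is asymptotic to $|\Theta(z)|^2\exp\{2\pi s_k^2\,\xi\cdot Y^{-1}\xi\}$, which is unbounded. This contradiction shows that $G$ is finite.
\end{proof}

The next proposition contains the first assertion of Theorem~\ref{T:half}. For $\Sigma=[-2,2]$ it was proved in \cite{dhks}.

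\begin{prop}\label{P:ess}
Let $\Sigma$ be a finite gap set of capacity one. If $\sigma_{\rm ess}(H^+)\subseteq\Sigma$, then $V(n)-V_0(n)\to0$ for some periodic potential $V_0$ with spectrum $\Sigma$.
\end{prop}

\begin{proof}
A right limit of $V$ is a pointwise limit of translates $V(\cdot+n_j)$ with $n_j\to\infty$. Right limits exist by compactness, and by Weyl's criterion their spectra lie in $\sigma_{\rm ess}(H^+)$. Pick one. By Theorems~\ref{T:line} and~\ref{T:per}, it has some period $p$ and its spectrum is $\Sigma$. So $\Sigma=\Delta^{-1}([-2,2])$, where $\Delta$ is its discriminant, a monic polynomial of degree $p$.

The operator $H$ associated with any other right limit obeys $\|\Delta(H)\|\le2$. By Theorem~\ref{T:cheb} it has period $p$. By Proposition~\ref{P:magic} it obeys $\Delta(H)=S^p+S^{-p}$, and applying this to Floquet solutions shows that its discriminant is $\Delta$.

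Only finitely many $p$-periodic potentials have a given discriminant. Indeed, up to sign, the coefficients of the discriminant are the elementary symmetric functions of the $p$ values of the potential, plus terms of lower degree. So the complex solutions form a bounded, and hence finite, algebraic set.

Thus the vectors $(V(kp+1),\ldots,V(kp+p))$ have finitely many limit points as $k\to\infty$, while their successive differences tend to zero. They therefore converge.
\end{proof}

\section{Verblunsky Coefficients for Block Jacobi Matrices}\label{S:4}

In the setting of Theorem~\ref{T:half}, we now know that $\Sigma=\Delta^{-1}([-2,2])$ for a discriminant $\Delta$ of some degree $p$. Group the sites into blocks of length $p$. Then $J=\Delta(H^+)$ takes the form
\begin{equation}
[J\psi]_n=A_{n-1}^*\psi_{n-1}+B_n\psi_n+A_n\psi_{n+1},\qquad\psi_0=0,
\end{equation}
with bounded sequences of real $p\times p$ matrices $A_n$ and $B_n=B_n^*$. Each $A_n$ is triangular with ones on the diagonal. In this section we use just two properties of $J$:
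\begin{equation}\label{E:hyp}
|\det A_n|=1,\quad\text{and}\quad\chi_{\R\setminus[-2,2]}(J)\text{ has finite rank.}
\end{equation}

A \emph{Dirichlet solution} is a real sequence, not necessarily square summable, that obeys $J\psi=E\psi$ for all $n\ge1$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $f\lesssim h$ if $f\le Ch$ for some constant $C$.

When $J$ has no bound states, the formulae \eqref{E:A} and \eqref{E:B} below are the matrix Geronimus relations \cite{dps}. We derive them directly in order to allow finitely many bound states.

\begin{lemma}\label{L:ger}
After conjugating $J$ by a block diagonal orthogonal matrix, one can find real symmetric matrices $-1<\gamma_k<1$, defined for large $k$, such that for large $n$,
\begin{align}
A_n&=\sqrt{1-\gamma_{2n-1}}\,\sqrt{1-\gamma_{2n}^2}\,\sqrt{1+\gamma_{2n+1}},\label{E:A}\\
B_n&=\sqrt{1-\gamma_{2n-1}}\,\gamma_{2n}\sqrt{1-\gamma_{2n-1}}-\sqrt{1+\gamma_{2n-1}}\,\gamma_{2n-2}\sqrt{1+\gamma_{2n-1}}.\label{E:B}
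\end{align}
Moreover, every Dirichlet solution at $E=\pm2$ obeys
\begin{equation}\label{E:edge}
A_n\psi_{n+1}=\pm\sqrt{1-\gamma_{2n-1}}\,(1\mp\gamma_{2n})\sqrt{1-\gamma_{2n-1}}\,\psi_n.
\end{equation}
\end{lemma}

\begin{proof}
Let $J_n$ be the truncation of $J$ to the first $n$ blocks. The number of negative eigenvalues of $2\mp J_n$ is non-decreasing in $n$ and, by \eqref{E:hyp}, bounded. So it is eventually constant.

From then on, $2\mp J_n$ is invertible. For a null vector $\psi$ would have $\psi_n\ne0$, and so would pair non-trivially with some vector in block $n+1$; this would give $2\mp J_{n+1}$ an extra negative direction. By additivity of inertia, the Schur complement $P_n^\pm$ of $2\mp J_{n-1}$ in $2\mp J_n$ is positive definite for large $n$. These matrices obey
\begin{equation}\label{E:schur}
P_{n+1}^\pm=2\mp B_{n+1}-A_n^*(P_n^\pm)^{-1}A_n,
\end{equation}
and Dirichlet solutions at $\pm2$ obey $A_n\psi_{n+1}=\pm P_n^\pm\psi_n$.

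Define $\gamma_{2n-1}<1$ and $-1<\gamma_{2n}<1$ by
\[
1-\gamma_{2n-1}=\tfrac12(P_n^++P_n^-),\qquad P_n^\pm=\sqrt{1-\gamma_{2n-1}}\,(1\mp\gamma_{2n})\sqrt{1-\gamma_{2n-1}}.
\]
This gives \eqref{E:edge}. Adding the two equations \eqref{E:schur} yields
\[
1+\gamma_{2n+1}=A_n^*(1-\gamma_{2n-1})^{-1/2}(1-\gamma_{2n}^2)^{-1}(1-\gamma_{2n-1})^{-1/2}A_n>0.
\]
So \eqref{E:A} holds with an orthogonal matrix $O_n$ inserted before the last factor. Conjugating $J$ by $\bigoplus G_n$ replaces $O_n$ by $G_nO_nG_{n+1}^*$, so the choice $G_{n+1}=G_nO_n$ removes it. Subtracting the two equations \eqref{E:schur} now gives \eqref{E:B}.
\end{proof}

Put $\beta_k=\artanh\gamma_k$. Let $\tilde\beta_k=\beta_k+\frac1k$ for odd $k$ and $\tilde\beta_k=\beta_k$ for even $k$. All sums over $k$ begin at some fixed large index. The next proposition is a matrix counterpart of the estimates in \cite[\S4]{dk}; the shift by $\frac1k$ turns the inequality there into an identity.

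\begin{prop}\label{P:hardy}
As $N\to\infty$,
\begin{gather}
\sum_{k\ge N}\|\beta_k\|_2^2\lesssim N^{-1},\label{E:tail}\\
\sum_{k\le N}k\,\|\tilde\beta_k\|_2^2=\tfrac p2\log N+O(1).\label{E:budget}
\end{gather}
\end{prop}

\begin{proof}
Let $b_n=\tr\beta_{2n+1}$ and $c_k=\tr\log\cosh\beta_k$. Since $1\pm\gamma_k=e^{\pm\beta_k}/\cosh\beta_k$, taking determinants in \eqref{E:A} gives
\begin{equation}\label{E:det}
b_n-b_{n-1}=c_{2n-1}+2c_{2n}+c_{2n+1}.
\end{equation}
By convexity, $c_{2n+1}\ge p\log\cosh(b_n/p)$. Therefore $y_n=\tanh(b_n/p)\in(-1,1)$ obeys $(1+y_n)(1-y_{n-1})\ge1$, that is,
\[
y_n\ge\frac{y_{n-1}}{1-y_{n-1}}.
\]
The map $y\mapsto y/(1-y)$ is increasing, and its $j$th iterate is $y/(1-jy)$. If some $y_m$ were positive, the sequence would eventually reach $1$. Hence $-1/(j+1)\le y_{m+j}\le0$, and so $-C/n\le b_n\le0$. Summing \eqref{E:det} gives $\sum_{k\ge N}c_k\lesssim1/N$, which implies \eqref{E:tail}.

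By \eqref{E:tail}, $c_k=\frac12\|\beta_k\|_2^2+O(\|\beta_k\|_2^4)$ and $\sum k\|\beta_k\|_2^4<\infty$. Multiply \eqref{E:det} by $n$ and sum by parts. The result is
\[
\tfrac12\sum_{k\le N}k\|\beta_k\|_2^2=-\sum_{k\le N,\ k\text{ odd}}\tr\beta_k+O(1).
\]
Expanding $\|\tilde\beta_k\|_2^2$ now gives \eqref{E:budget}.
\end{proof}

Two consequences of \eqref{E:tail} will be used repeatedly:
\begin{equation}\label{E:l1}
\sum_{N\le k<2N}\|\beta_k\|_2\lesssim1,\qquad\sum_{k\ge N}k^{-1}\|\beta_k\|_2\lesssim N^{-1}.
\end{equation}

We next rewrite the eigenvalue equation at $E=2\cos\theta$ as a first order system. Given a real solution $\psi$, let
\[
L_n=\sqrt{1-\gamma_{2n-1}}\,\psi_n,\qquad M_n=\sqrt{1+\gamma_{2n+1}}\,\psi_{n+1}.
\]
For $0<\theta<\pi$, define $L_n'$ and $M_n'$ by
\begin{align*}
\sin\theta\,L_n'&=(\cos\theta-\gamma_{2n})L_n-\sqrt{1-\gamma_{2n}^2}\,M_n,\\
\sin\theta\,M_n'&=\sqrt{1-\gamma_{2n}^2}\,L_n-(\cos\theta+\gamma_{2n})M_n.
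\end{align*}
For $\theta\in\{0,\pi\}$ we consider only Dirichlet solutions and put $L_n'=M_n'=0$. Acting on $\R^p\oplus\R^p$, let
\[
R=\begin{pmatrix}\cos\frac\theta2&-\sin\frac\theta2\\ \sin\frac\theta2&\cos\frac\theta2\end{pmatrix},\qquad D_k=\begin{pmatrix}e^{-\beta_k}&0\\0&e^{\beta_k}\end{pmatrix}.
\]

\begin{lemma}
The vectors $Z_{2n}=R(L_n,L_n')$ and $Z_{2n+1}=(M_n,M_n')$ obey
\begin{equation}\label{E:Z}
Z_{k+1}=RD_kZ_k.
\end{equation}
\end{lemma}

\begin{proof}
One computes
\[
RD_kR=(1-\gamma_k^2)^{-1/2}\begin{pmatrix}\cos\theta-\gamma_k&-\sin\theta\\ \sin\theta&\cos\theta+\gamma_k\end{pmatrix}.
\]
So for even $k$, \eqref{E:Z} is a restatement of the definitions of $L_n'$ and $M_n'$ or, when $\theta\in\{0,\pi\}$, of \eqref{E:edge}. For $k=2n-1$, it says that $L_n=e^{-\beta_k}M_{n-1}$, which is clear, and that
\[
\sqrt{1-\gamma_k}\,L_n'=\sqrt{1+\gamma_k}\,M_{n-1}'.
\]
When $\theta\in\{0,\pi\}$, both sides vanish. Otherwise, multiply by $\sin\theta$ and use \eqref{E:A} and \eqref{E:B}; the relation becomes $[J\psi]_n=2\cos\theta\,\psi_n$.
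\end{proof}

Note that $|Z_{2n}|$ is comparable to $|\psi_n|+|\psi_{n+1}|$, locally uniformly in $\theta\in(0,\pi)$. When $\theta\in\{0,\pi\}$, it is comparable to each of $|\psi_n|$ and $|\psi_{n+1}|$.

Let $\cS$ be a space of solutions of \eqref{E:Z}, all with the same $\theta$, and fix a basis for it. We write $v_k(\cS)$ for the volume spanned by the basis vectors at index $k$, and $\Pi$ for the orthogonal projection onto their span. In terms of the $p\times p$ blocks of $\Pi$, put
\[
\Xi_k=\Xi_k(\cS)=\Pi_{11}-\Pi_{22}.
\]
These matrices play the role of the cosine of the Pr\"ufer angle. Parts (b) and (c) below are almost orthogonality statements of the kind used in \cite{kls}.

\begin{lemma}\label{L:prufer}
{\rm(a)} $\log v_{k+1}(\cS)-\log v_k(\cS)=-\tr(\beta_k\Xi_k)+O(\|\beta_k\|_2^2)$.

{\rm(b)} For two spaces with distinct parameters $\theta,\theta'\in[0,\pi]$,
\[
\Bigl|\sum_{K\le k<K'}\tfrac1k\tr(\Xi_k\Xi_k')\Bigr|\lesssim\frac1{K|\theta-\theta'|},
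\]
with a constant that does not depend on the spaces or the parameters.

{\rm(c)} If $0<\theta<\pi$, then
\[
\sum_{k\le N}\tfrac1k\|\Xi_k\|_2^2\le\tfrac12\dim\cS\cdot\log N+O(1),\qquad\sum_{k\le N,\ k\text{ odd}}\tfrac1k\tr\Xi_k=O(1).
\]

{\rm(d)} For Dirichlet solutions at $E=\pm2$, the matrix $(\pm1)^{k+1}\Xi_k$ is an orthogonal projection of rank $\dim\cS$. Nested spaces give nested projections.
\end{lemma}

\begin{proof}
Let the columns of $O$ be an orthonormal basis for the range of $\Pi$. Then
\[
v_{k+1}^2/v_k^2=\det(O^*D_k^2O)=1-2\tr(\beta_k\Xi_k)+O(\|\beta_k\|_2^2),
\]
which is (a).

Let $\Upsilon_k=\Pi_{12}+\Pi_{21}$ and $X_k=\Xi_k+i\Upsilon_k$. The projection at index $k+1$ is $R\Pi R^*+O(\|\beta_k\|_2)$, and consequently
\[
X_{k+1}=e^{i\theta}X_k+O(\|\beta_k\|_2).
\]
If a bounded sequence obeys $x_{k+1}=e^{i\varphi}x_k+O(\|\beta_k\|_2)$, then summation by parts and \eqref{E:l1} give
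\begin{equation}\label{E:abel}
|e^{i\varphi}-1|\,\Bigl|\sum_{K\le k<K'}x_k/k\Bigr|\lesssim1/K.
\end{equation}
Now $2\tr(\Xi_k\Xi_k')=\operatorname{Re}\tr(X_kX_k')+\operatorname{Re}\tr(X_k\overline{X_k'})$. Both $\theta\pm\theta'$ are at distance at least $|\theta-\theta'|$ from $2\pi\Z$, so (b) follows from \eqref{E:abel}.

For (c), let $\Pi'$ be the conjugate of $\Pi$ by $\bigl(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\bigr)$. Then
\[
\Pi-\Pi'=\begin{pmatrix}\Xi_k&\Upsilon_k\\ \Upsilon_k&-\Xi_k\end{pmatrix},
\]
so $2\|X_k\|_2^2=\|\Pi-\Pi'\|_2^2\le2\dim\cS$. Also, $2\|\Xi_k\|_2^2=\|X_k\|_2^2+\operatorname{Re}\tr X_k^2$. It remains to apply \eqref{E:abel} with $\varphi=2\theta$, $\theta$, and $\theta+\pi$.

In case (d), $Z_k$ lies in the first copy of $\R^p$, except when $E=-2$ and $k$ is even, in which case it lies in the second.
\end{proof}

\section{Counting Embedded Eigenvalues}\label{S:5}

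We return to $J=\Delta(H^+)$. The polynomial $\Delta^2-4$ has $2g+2$ simple roots, the edges of $\Sigma$, and $p-1-g$ double roots, the \emph{closed gaps}.

Let $u_x$ be the solution of $H^+u=xu$ with $u(0)=0$ and $u(1)=1$, and let $\dot u_x=\partial u_x/\partial x$. For any polynomial $q$,
\begin{equation}\label{E:dot}
q(H^+)u_x=q(x)u_x,\qquad q(H^+)\dot u_x=q(x)\dot u_x+q'(x)u_x.
\end{equation}
So $u_x$ is a Dirichlet solution for $J$ at energy $\Delta(x)$. If $x$ is a closed gap, then so is $\dot u_x$. By \eqref{E:dot}, all these sequences are linearly independent.

\begin{prop}\label{P:count}
Under the hypotheses of Theorem~\ref{T:half}, $H^+$ has at most $g$ eigenvalues in $\Sigma$.
\end{prop}

\begin{proof}
Suppose that $X\subset\Sigma$ is a set of $g+1$ eigenvalues. We will form a product of volumes, bound it from below using \eqref{E:budget}, and bound it from above using square summability.

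For $E\in(-2,2)$, let $\cS_E=\spn\{u_x:x\in X,\ \Delta(x)=E\}$, and let $d$ be the sum of the dimensions of these spaces. At the energies $\pm2$, let $X_0^\pm$ be the set of points of $X$ at which $\Delta=\pm2$, and let $X_1^\pm$ be the set of closed gaps, not in $X$, at which $\Delta=\pm2$. Write $s^\pm=\#X_0^\pm$ and $r^\pm=\#X_1^\pm$. Suppressing the sign, define
\begin{gather*}
\cS_0=\spn\{u_x:x\in X_0\},\qquad\cS'=\spn\{u_x:x\in X_1\},\\
\cS_1=\cS_0+\cS',\qquad\cS_2=\cS_1+\spn\{\dot u_x:x\in X_1\}.
\end{gather*}
Volumes are computed in the bases displayed. Put
\[
\Phi_N=\prod_Ev_N(\cS_E)^2\cdot\prod_\pm N^{-s^\pm}\,\frac{v_N(\cS_0^\pm)\,v_N(\cS_1^\pm)^2}{v_N(\cS_2^\pm)},
\qquad m=d+\sum_\pm(2s^\pm+r^\pm).
\]
We have $d+s^++s^-=g+1$, and each of the $p-1-g$ closed gaps lies in one of the sets $X_0^\pm$, $X_1^\pm$. Therefore $m\ge p$.

\smallskip
\noindent\emph{The lower bound.} Let
\[
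\Xi_k=2\sum_E\Xi_k(\cS_E)+\sum_\pm\bigl[\Xi_k(\cS_0^\pm)+2\,\Xi_k(\cS_1^\pm)-\Xi_k(\cS_2^\pm)\bigr].
\]
By Lemma~\ref{L:prufer}(d), the matrix in square brackets is $(\pm1)^{k+1}$ times a symmetric matrix whose non-zero eigenvalues are $2$, $1$, and $-1$, with multiplicities $s^\pm$, $r^\pm$, and $r^\pm$. So its trace is $2s^\pm$ for odd $k$, and its squared norm is $4s^\pm+2r^\pm$. Together with parts (b) and (c) of that lemma, this gives
\[
\sum_{k<N,\ k\text{ odd}}\tfrac1k\tr\Xi_k=(s^++s^-)\log N+O(1),\qquad
\sum_{k<N}\tfrac1k\|\Xi_k\|_2^2\le2m\log N+O(1).
\]
The first of these relations and part (a) show that
\[
\log\Phi_N=-\sum_{k<N}\tr(\tilde\beta_k\Xi_k)+O(1).
\]
By the second relation, \eqref{E:budget}, and the Cauchy--Schwarz inequality,
\[
\log\Phi_N\ge-\sqrt{pm}\,\log N-C\ge-m\log N-C.
\]
Consequently,
\begin{equation}\label{E:lower}
\Phi_N^{1/m}\gtrsim1/N.
\end{equation}

\smallskip
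\noindent\emph{The upper bound.} Take $N=2n$, fix a sign, and write $v=v_{2n}$. Let $K_n$ be the $r\times r$ matrix
\[
K_n(x,y)=\sum_{j\le np}u_x(j)u_y(j),\qquad x,y\in X_1.
\]
Let $q$ be the monic polynomial with simple roots at $X_0\cup X_1$. Its degree is at most $p$. Consider the bilinear form
\[
\mathcal B(f,h)=\sum_{j\le np}\bigl\{[q(H^+)f](j)\,h(j)-f(j)\,[q(H^+)h](j)\bigr\},\qquad f,h\in\cS_2.
\]
As $q(H^+)$ is symmetric and has bandwidth at most $p$, only the blocks $n$ and $n+1$ contribute. Hence $|\mathcal B(f,h)|\lesssim|Z_{2n}(f)|\,|Z_{2n}(h)|$. By \eqref{E:dot}, $\mathcal B$ vanishes on $\cS_1\times\cS'$, while $\mathcal B(\dot u_x,u_y)=q'(x)K_n(x,y)$ for $x,y\in X_1$.

We may therefore replace each $\dot u_x$ by its component orthogonal to $\cS_1$ at index $2n$ without changing these values. The components span a volume $v(\cS_2)/v(\cS_1)$. Taking determinants, we find
\[
\det K_n\lesssim\frac{v(\cS_2)}{v(\cS_1)}\,v(\cS').
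\]
Next, $v(\cS_1)\le v(\cS_0)v(\cS')$. Also $v(\cS')^2\lesssim\det(K_n-K_{n-1})$, since $K_n-K_{n-1}$ is the Gram matrix of the $n$th blocks. Thus
\[
\frac{v(\cS_0)\,v(\cS_1)^2}{v(\cS_2)}\lesssim v(\cS_0)^2\,\frac{\det(K_n-K_{n-1})}{\det K_n}.
\]

By Hadamard's inequality, $\Phi_{2n}$ is now bounded by a constant times a product of $m$ non-negative sequences, of three kinds.
\begin{enumerate}
\item For each $x\in X$ with $|\Delta(x)|<2$, there is the sequence $|Z_{2n}(u_x)|^2$. It is summable.
\item For each $x\in X_0^\pm$, there are two copies of $n^{-1/2}|Z_{2n}(u_x)|$. By Cauchy--Schwarz, the sum over $n\le M$ is $O(\sqrt{\log M})$.
\item For each sign, there are $r$ copies of $[\det(K_n-K_{n-1})/\det K_n]^{1/r}$. By the arithmetic-geometric mean inequality, this is at most
\[
\tfrac1r\tr(1-K_n^{-1}K_{n-1})\le\tfrac1r\bigl[\log\det K_n-\log\det K_{n-1}\bigr].
\]
Solutions grow at most polynomially, by \eqref{E:l1} and \eqref{E:Z}. So the sum over $n\le M$ is $O(\log M)$.
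\end{enumerate}
As $X$ is not empty, at least one sequence is of the first or second kind. H\"older's inequality then gives $\sum_{n\le M}\Phi_{2n}^{1/m}=o(\log M)$, which contradicts \eqref{E:lower}.
\end{proof}

\section{Absence of Singular Continuous Spectrum}\label{S:6}

If a vector has singular continuous spectral measure for $H^+$, then it does for $\Delta(H^+)$ as well. So, in view of Propositions~\ref{P:ess} and~\ref{P:count}, the next result completes the proof of Theorem~\ref{T:half}.

\begin{prop}\label{P:sc}
A block Jacobi matrix obeying \eqref{E:hyp} has no singular continuous spectrum.
\end{prop}

The only estimate from Proposition~\ref{P:hardy} that is needed is \eqref{E:tail}. The idea, due to Kiselev \cite{kis}, is that at any one scale the transfer matrices can be large near only boundedly many energies. It was applied to scalar Verblunsky coefficients in \cite{dam}.

Let $\mu$ be the matrix-valued spectral measure of the first block. That block is cyclic, so it suffices to study $\tr\mu$. Let $T_k(E)$ be the transfer matrix taking $(\psi_1,\psi_0)$ to $(\psi_{k+1},\psi_k)$, with the convention $A_0=1$.

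\begin{lemma}\label{L:meas}
There are constants $c,C>0$ with the following property. If $E\in[-2,2]$, $n\ge2$, and $\|T_k(E)^{\pm1}\|\le\Lambda$ for $0\le k\le n$, then
\[
\tr\mu\bigl([E-\delta,E+\delta]\bigr)\le C\Lambda^2/n\qquad\text{for }\delta=c/(n\Lambda^6).
\]
\end{lemma}

\begin{proof}
Let $U_k(x)$ be the matrix Dirichlet solution with $U_1=1$, so that $\int U_j\,d\mu\,U_k^*=\delta_{jk}$. Put
\[
K=\sum_{k\le n}U_k(E)^*U_k(E),\qquad F(x)=K^{-1}\sum_{k\le n}U_k(E)^*U_k(x).
\]
Then $K\gtrsim n\Lambda^{-2}$, $F(E)=1$, and $\int F\,d\mu\,F^*=K^{-1}$.

The matrix $T_k(E)^{-1}T_k(x)$ is a product of $k$ factors, each of the form $1+O(|x-E|\Lambda^2)$. So for $|x-E|\le\delta$ we have $\|U_k(x)-U_k(E)\|\lesssim n\delta\Lambda^3$, and therefore $\|F(x)-1\|\lesssim n\delta\Lambda^6$. If $c$ is small, then $F^*F\ge\frac14$ on the interval, whose measure is thus at most $4\tr K^{-1}$.
\end{proof}

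Fix a compact interval $I\subset(0,\pi)$. For $\theta\in I$ and $m\ge m_0$, with $m_0$ large, define
\[
d_m(\theta)=\max_{2^m\le k<2^{m+1}}\log\|RD_k\cdots RD_{2^m}\|.
\]
These products are symplectic, so each has the same norm as its inverse. By \eqref{E:l1}, $0\le d_m\le C$.

\begin{lemma}\label{L:sieve}
If the points $\theta_j\in I$ are $2^{-m/2}$-separated, then $\sum_jd_m(\theta_j)^2\lesssim1$.
\end{lemma}

\begin{proof}
For each $j$, choose a solution of \eqref{E:Z} and an index $k_j$ that realize the maximum. By Lemma~\ref{L:prufer}(a) and \eqref{E:tail},
\[
d_m(\theta_j)=-\sum_{2^m\le k<k_j}\tr(\beta_k\Xi_k^j)+O(2^{-m}).
\]
Regard $(k^{-1/2}\Xi_k^j)_{2^m\le k<k_j}$, extended by zero, as a vector in the space of matrix sequences on $[2^m,2^{m+1})$. There are $O(2^{m/2})$ such vectors, each of norm at most one. By Lemma~\ref{L:prufer}(b), their mutual inner products are $O(2^{-m/2})$. So their Gram matrix has bounded norm. By \eqref{E:tail}, the vector $(k^{1/2}\beta_k)$ also has bounded norm, and the claim follows from Bessel's inequality.
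\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sc}]
Let $\nu$ be the continuous part of $\tr\mu$, transferred to $I$ by $E=2\cos\theta$. We must show that $\nu$ is absolutely continuous. Put
\[
\Omega_M=\Bigl\{\theta\in I:\sum_{m<M}d_m(\theta)>\tfrac{\log2}4M\Bigr\}.
\]
Choose $\varepsilon>0$ so small that the terms with $m\le\varepsilon M$ contribute at most $\frac{\log2}8M$. If $\theta_1,\ldots,\theta_l\in\Omega_M$ are $2^{-\varepsilon M/2}$-separated, then Lemma~\ref{L:sieve} gives
\[
l\bigl(\tfrac{\log2}8M\bigr)^2\le\sum_jM\sum_{\varepsilon M<m<M}d_m(\theta_j)^2\lesssim M^2.
\]
So $\Omega_M$ can be covered by $l_0$ intervals of length $2^{1-\varepsilon M/2}$, where $l_0$ does not depend on $M$. As $\nu$ is continuous, $\nu(\Omega_M)\to0$.

At points of $I\setminus\Omega_M$, Lemma~\ref{L:meas} applies with $n=2^{M-1}$ and $\Lambda=C2^{M/4}$. Hence, for large $M$,
\begin{equation}\label{E:light}
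\nu(I')\lesssim2^{-M/2}\quad\text{if $I'$ is an interval meeting $I\setminus\Omega_M$ with $|I'|\le2^{-3M}$.}
\end{equation}
Let $M_i=L^i$, where $L\ge2$ is an integer with $\varepsilon L\ge8$. The intervals covering $\Omega_{M_{i+1}}$ have length at most $2^{-3M_i}$, so \eqref{E:light} gives $\nu(\Omega_{M_{i+1}}\setminus\Omega_{M_i})\lesssim2^{-M_i/2}$. Therefore
\[
\nu\Bigl(\bigcup_{i\ge j}\Omega_{M_i}\Bigr)\le\nu(\Omega_{M_j})+C\sum_{i\ge j}2^{-M_i/2}\to0\quad\text{as }j\to\infty.
\]
It thus suffices to study $\nu$ on each of the sets $G_j=I\setminus\bigcup_{i\ge j}\Omega_{M_i}$.

Let $I'$ be a short interval meeting $G_j$. Applying \eqref{E:light} with the largest admissible $M_i$ gives $\nu(I')\lesssim|I'|^{1/(6L)}$. By Lemma~\ref{L:sieve}, the set $\{d_m>m^{-2}\}$ can be covered by $O(m^4)$ intervals of length $2^{1-m/2}$. So its intersection with $G_j$ has measure $O(m^42^{-m/(12L)})$. By the Borel--Cantelli lemma, $\sum_md_m(\theta)<\infty$ for $\nu$-almost every $\theta$.

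At such points the transfer matrices and their inverses are bounded, and Lemma~\ref{L:meas} shows that $\nu$ has finite upper derivative. The set where this holds carries no singular measure.
\end{proof}

\section{An Example With $g$ Embedded Eigenvalues}\label{S:7}

Here we prove Theorem~\ref{T:sharp}. For $g=0$ the free operator will do, so let $p=g+1\ge3$ be odd. We perturb a weak periodic potential by two terms. The first, of Wigner--von~Neumann type, produces the eigenvalues. By itself it would create infinitely many bound states at the two outer edges of the spectrum. The second term shares this attraction among all $2p$ edges, so that none of them exceeds the critical strength.

Let $v$ be the $p$-periodic sequence with $v(0)=-1$, $v(1)=1$, and $v(n)=0$ for $2\le n\le p-1$. Let $H_0$ be the whole-line operator with potential $\varepsilon v$. Its discriminant is
\begin{equation}\label{E:disc}
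\Delta(2\cos k)=2\cos pk-\varepsilon^2\,\frac{\sin(p-1)k}{\sin k}.
\end{equation}
At $k=\pi m/p$, $1\le m\le p-1$, this equals $(-1)^m(2+\varepsilon^2)$. So $\Sigma=\sigma(H_0)$ has $g$ gaps.

Choose $a>1$ and $b<\frac14$ with $(p-1)(a^2-4b)<1$. Let $\theta_l=(2l-1)\pi/(2p)$, where $l$ runs over the $g$ integers in $[1,p]$ other than $(p+1)/2$. Define
\[
W(n)=a\sum_l\sin\theta_l\,e^{2i\theta_ln},\quad Y=-\frac{bp^2}{2\varepsilon}\,v,\quad V(n)=\varepsilon v(n)+\frac{W(n)}n+\frac{Y(n)}{n^2}.
\]
The set of $\theta_l$ is symmetric about $\pi/2$, so $W$ is real. Note also that $W(n+p)=-W(n)$.

\begin{lemma}\label{L:finite}
For small $\varepsilon>0$, the set $\sigma(H^+)\setminus\Sigma$ is finite.
\end{lemma}

\begin{proof}
We use a Kneser-type criterion at the band edges; compare \cite{schmidt}. Let $e$ be an edge of $\Sigma$, with $\Delta(e)=2s$, $s=\pm1$. Let $\phi$ be the real solution of $H_0\phi=e\phi$ with $\phi(n+p)=s\phi(n)$. We normalize it by $\langle\phi^2\rangle=1$, where $\langle\cdot\rangle$ denotes the mean over $2p$ sites.

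For small $\varepsilon$, $\phi$ has no zeros. At the two outer edges, this is because it tends to $(\pm1)^n$, up to sign. At an inner edge, first order perturbation theory shows that it tends to a multiple of $\cos[\frac{\pi m}p(n-\frac12)\pm\frac\pi4]$, which has no integer zeros because $p$ is odd.

Let $\chi$ be the unique solution of $(H_0-e)\chi=-W\phi$ with $\chi(n+p)=-s\chi(n)$; it stays bounded as $\varepsilon\to0$. Put
\[
\kappa=\Bigl\langle\frac1{\phi(n)\phi(n+1)}\Bigr\rangle,\qquad c=\langle Y\phi^2\rangle+\langle W\phi\chi\rangle.
\]
We first show that $4\kappa c<1$ for small $\varepsilon$.

The derivative of $\Delta(e)$ with respect to the value of the periodic potential at $n$ is $-h(n+p)$, where $h$ is the solution with $h(n)=0$ and $h(n+1)=1$. By reduction of order, $h(n+p)=sp\kappa\,\phi(n)^2$. Summing over a period gives $\Delta'(e)=sp^2\kappa$, so $\kappa\ne0$. Differentiating \eqref{E:disc} in the direction $Y$ gives
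\[
\kappa\langle Y\phi^2\rangle=-sb\,\frac{\sin(p-1)k}{\sin k},\qquad e=2\cos k.
\]
Now let $\varepsilon\to0$. At an inner edge, $\kappa\to0$ and $\kappa\langle Y\phi^2\rangle\to b$, so $4\kappa c\to4b<1$. At an outer edge, $\kappa\langle Y\phi^2\rangle\to-(p-1)b$ and
\[
\kappa\langle W\phi\chi\rangle\to\sum_l\frac{a^2\sin^2\theta_l}{2-2\cos2\theta_l}=\frac{(p-1)a^2}4,
\]
so $4\kappa c\to(p-1)(a^2-4b)<1$. Fix $\varepsilon$ so that $4\kappa c<1$ at every edge.

The kernel of $H_0-e$ on $2p$-periodic sequences is spanned by $\phi$, and the right-hand side of
\[
(H_0-e)\chi_2=c\phi-Y\phi-W\chi+\chi(\cdot+1)-\chi(\cdot-1)
\]
is orthogonal to $\phi$. So this equation has a $2p$-periodic solution. The sequence $\psi=\phi+\chi/n+\chi_2/n^2$ then obeys $(H^+-e)\psi=c\psi/n^2+O(n^{-3})$.

We look for a true solution, for large $n$, of the form $\psi f$. In terms of
\[
y_n=n\,\psi(n)\psi(n+1)\Bigl[\frac{f(n+1)}{f(n)}-1\Bigr],
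\]
and as long as $y$ stays bounded, the equation reads
\[
y_n=y_{n-1}+\frac1n\Bigl[y_{n-1}-\frac{y_{n-1}^2}{\phi(n-1)\phi(n)}-c\,\phi(n)^2\Bigr]+O(n^{-2}).
\]
Over one period, $y_{n+p}=y_n+\frac pn[y_n-\kappa y_n^2-c]+O(n^{-2})$. Since $4\kappa c<1$, this quadratic has a simple root at which it is decreasing. For large $n$, a small interval about that root is mapped into itself. So there is a bounded solution $y_n$, and for it $f$ is eventually of one sign.

We have found a solution at energy $e$ that eventually has the same signs as $\phi$. By Sturm oscillation theory \cite{teschl}, the truncations of $H^+$ and $H_0$ to $[1,n]$ have the same number of eigenvalues above $e$, up to $O(1)$. This holds at every edge. The truncations of $H_0$ have boundedly many eigenvalues outside $\Sigma$, and hence so do those of $H^+$. As the latter converge strongly to $H^+$, the lemma follows.
\end{proof}

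Let $E_l$ be the zero of $\Delta$ that tends to $2\cos\theta_l$ as $\varepsilon\to0$. These are $g$ distinct points in the interior of $\Sigma$.

\begin{lemma}\label{L:decay}
For small $\varepsilon>0$, the difference equation with potential $V$ has a non-zero square summable solution at each energy $E_l$.
\end{lemma}

\begin{proof}
At $E_l$, the transfer matrix of $H_0$ across $2p$ sites is $-1$. So the transfer matrix for $V$ across the sites $2pj+1,\ldots,2pj+2p$ is $-[1+M/j+O(j^{-2})]$. The real matrix $M$ does not involve $Y$ and depends continuously on $\varepsilon\ge0$.

To compute $M$ at $\varepsilon=0$, write solutions as $\alpha e^{i\theta_ln}+\bar\alpha e^{-i\theta_ln}$. A potential $W(n)/n$ at the site $n$ changes $\alpha$ by
\[
\frac{iW(n)}{2n\sin\theta_l}\bigl(\alpha+\bar\alpha e^{-2i\theta_ln}\bigr).
\]
Summing over $2p$ sites shows that $M$ acts as $\alpha\mapsto\frac{ia}2\bar\alpha$, which has eigenvalues $\pm a/2$. For small $\varepsilon$, therefore, $M$ has distinct real eigenvalues, one of which is $-\eta<-\frac12$. By the discrete Levinson theorem \cite{bl}, there is a solution that is $O(n^{-\eta})$.
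\end{proof}

It remains to arrange the boundary condition at all $g$ energies at once.

\begin{lemma}\label{L:match}
Every element of $SL(2,\R)^g$ is the $g$-tuple of transfer matrices, at the energies $E_l$, of some finite string of real potential values.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the semigroup generated by the tuples $\tau_s=\bigl(\begin{smallmatrix}E_l-s&-1\\1&0\end{smallmatrix}\bigr)_l$, $s\in\R$. Four periods of $\varepsilon v$ give the identity. As $v$ takes the value zero, $\Gamma$ contains $\tau_0^{-1}$. It therefore contains $\tau_{-s}\tau_0^{-1}$, which equals $\bigl(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\bigr)$ in every factor, and so $\Gamma$ is a group.

Conjugating these elements by $\tau_0$ gives the lower triangular unipotent matrices, again the same in every factor. Hence $\Gamma$ contains the diagonal copy of $SL(2,\R)$. Consequently it contains
\[
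\tau_0\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)=\bigl(\begin{smallmatrix}1&E_l\\0&1\end{smallmatrix}\bigr)_l
\]
and, by conjugation and inversion, the one-parameter groups $\bigl(\begin{smallmatrix}1&sE_l\\0&1\end{smallmatrix}\bigr)_l$ and $\bigl(\begin{smallmatrix}1&0\\sE_l&1\end{smallmatrix}\bigr)_l$.

The Lie algebra generated by the one-parameter groups we have found contains $(q(E_l)X)_l$ for every real polynomial $q$ and every $X\in\mathfrak{sl}(2,\R)$. As the $E_l$ are distinct, it is the whole Lie algebra. So these subgroups generate $SL(2,\R)^g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
By Lemma~\ref{L:match}, there is a string $s_1,\ldots,s_N$ whose transfer matrix at each $E_l$ carries Dirichlet initial data to the initial data of the solution in Lemma~\ref{L:decay}. The half-line operator with potential
\[
s_1,\ldots,s_N,V(1),V(2),\ldots
\]
then has every $E_l$ as an eigenvalue. It is a finite rank perturbation of the direct sum of a finite matrix and the operator in Lemma~\ref{L:finite}, so it has finitely many points of spectrum outside $\Sigma$. By Theorem~\ref{T:half}, it has no further eigenvalues in $\Sigma$.
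\end{proof}

\end{document}
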